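# Blowup beyond the exponent 1/2 for the dissipative Córdoba–Córdoba–Fontelos equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equation $\theta_t-(H\theta)\theta_x+\nu\Lambda^\sigma\theta=0$ is globally regular for $\sigma\ge1$, $\nu>0$, and has singular solutions for $\sigma<1/2$. The range $1/2\le\sigma<1$ has been open since 2008, and a $C^{1/2}$ estimate has been conjectured that would lead to global regularity there. We prove that there is $\sigma_*>1/2$ such that smooth solutions blow up for every $\sigma<\sigma_*$, on the line and on the circle. The conjectured estimate fails for general smooth data. The proof constructs infinitely many smooth self-similar profiles whose Hölder exponents oscillate around $1/2$. It uses no forcing and no computer assistance.

## 1. Introduction

Let $Hf(x)=\frac1\pi\,\mathrm{p.v.}\int\frac{f(y)}{x-y}dy$ and $\Lambda=H\partial_x$. We study
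$$\theta_t-(H\theta)\theta_x+\nu\Lambda^\sigma\theta=0\tag{1.1}$$
on $\mathbb R$ and on $\mathbb T=\mathbb R/2\pi\mathbb Z$. The derivative $\omega=\theta_x$ solves
$$\omega_t=\omega H\omega+u\omega_x-\nu\Lambda^\sigma\omega,\qquad u_x=H\omega .$$
This is the dissipative generalized Constantin–Lax–Majda equation, with $a=1$ in the notation of [ALN] and $a=-1$ in that of [OSW]. The papers [ALN, ALSS] construct small global periodic solutions for this family. We address the complementary question of how much dissipation a large solution can overcome.

### Previous results

Córdoba, Córdoba and Fontelos [CCF] proved blowup for $\nu=0$. For $\nu>0$, solutions are global when $\sigma>1$ [CCF] and when $\sigma=1$ [D]. Li and Rodrigo [LR] proved blowup for $\sigma<1/2$. The different proofs of Kiselev [K] and Silvestre–Vicol [SV] stop at the same exponent. The range $1/2\le\sigma<1$ is still listed as open in [R].

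Silvestre and Vicol conjectured that vanishing viscosity solutions of the inviscid equation are bounded in $C^{1/2}$ at positive times. They expected this effect to give global regularity for $\sigma\ge1/2$.

Numerical work points the other way. An inviscid singularity with length scale $(T-t)^c$ should survive dissipation of order $\sigma<1/c$ [W1]. The stable even profile has $c\approx2.18$, but unstable profiles with $c<2$ have been computed [EF, W1, W2], suggesting blowup up to $\sigma\approx0.68$.

On the rigorous side, smooth self-similar profiles were constructed in [HQWW], and asymptotically self-similar inviscid solutions in [HL]. Singular profiles and traveling waves were constructed in [HTW]. To my knowledge, no smooth profile with $1<c<2$ has been proved to exist.

### New results

**Theorem 1.** There are $c\in(1,2)$ and a smooth function $\Omega>0$ with the following property. Let $\nu\ge0$ and $0<\sigma<\sigma_*:=1/c$. Then there is $\theta_0\in C_c^\infty(\mathbb R)$ whose solution of (1.1) is smooth on a finite interval $[0,T)$ and satisfies
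$$(T-t)\,\theta_x\big(x(t)+(T-t)^cy,\,t\big)\to\Omega(y)\qquad(t\uparrow T),$$
locally uniformly in $y$, for some curve $x(t)$. In particular,
$$[\theta(t)]_{C^\alpha}\to\infty\quad\text{for every }\alpha\in(1-1/c,\,1].$$
The same holds on $\mathbb T$ with $\theta_0\in C^\infty(\mathbb T)$.

Since $\sigma_*>1/2$, blowup occurs at $\sigma=1/2$ and on an interval above it. For $\nu=0$, vanishing viscosity limits coincide with the smooth solution on $[0,T)$. Their $C^{1/2}$ norm is therefore unbounded near $T$, so the estimate conjectured in [SV] fails for general smooth data.

The proof gives no numerical value for $\sigma_*$, and the range $\sigma_*\le\sigma<1$ remains open. We make no claim about the restricted class of even, bell-shaped data.

A *profile with exponent $c$* is a solution of
$$(cy-W)\Theta'=(c-1)\Theta,\qquad W'=H\Theta'.\tag{1.2}$$
It corresponds to the inviscid ansatz $\theta=(T-t)^{c-1}\Theta(x/(T-t)^c)$.

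**Theorem 2.** Let $\mu>0$ solve $\mu\tanh(\pi\mu/4)=1$. There is $C_0>0$ such that, for every large integer $n$, (1.2) has a solution in $C^\infty(\mathbb R)$ with
$$c=c_n=2+(-1)^n\big(C_0+o(1)\big)e^{-n\pi/\mu}.$$
Each of these solutions satisfies $\Theta'\asymp\langle y\rangle^{-1/c}$ and $(cy-W)/(y-1)\asymp1$.

### Method

Equation (1.2) has the singular solution
$$\Theta=2\operatorname{sgn}(y)|y|^{1/2}-2,\qquad W=2|y|^{1/2},\qquad c=2.\tag{1.3}$$
We replace its singularity by a smooth traveling wave of width $\delta$ (Section 3). The tail of the wave oscillates in $\log|y|$. An exact analysis of the linearization at (1.3) shows that this oscillation must change $c$ (Section 4). Matching selects a sequence $\delta_n\to0$, along which the change alternates in sign (Section 5). Section 6 deduces Theorem 1.

Matching through oscillatory tails goes back to Longuet-Higgins and Fox [LF], and is used for the heat equation in [CRS]. Traveling waves were proposed as inner profiles for this equation in [HTW]. Section 6 follows the finite-codimension strategy of [CRS, MRRS].

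## 2. Preliminaries

Fix a smooth even cutoff $\chi$, nonincreasing in $|y|$, equal to $1$ near $0$ and supported in $(-\frac14,\frac14)$. Put
$$m=\operatorname{sgn}(y)|y|^{1/2},\qquad D=m\partial_m=2y\partial_y,$$
$$\mathcal Wf(y)=\int_0^yHf=\frac1\pi\int\log\Big|1-\frac yx\Big|\,f(x)\,dx .$$
We write $f=\mathcal O(g)$ if $|D^jf|\le C_jg$ for every $j\ge0$. For $\ell\in\mathbb C$ let
$$g_\ell=\operatorname{sgn}(m)\operatorname{Re}\big(\ell|m|^{i\mu}\big).$$

### Conjugates and Mellin transforms

Call $w$ *conjugate* to $\phi$ if
$$w(y)=\text{const}+\frac1\pi\,\mathrm{p.v.}\int\Big(\frac1{y-x}+\frac x{1+x^2}\Big)\phi(x)\,dx .$$
Thus $\mathcal Wf$ is conjugate to $\int_0^yf$. Conjugation commutes with $D$. On each parity class it is, up to a constant, a convolution in $\log|m|$, with the classical symbols
$$|m|^z\mapsto-\tan\tfrac{\pi z}4\,\operatorname{sgn}(m)|m|^z,\qquad \operatorname{sgn}(m)|m|^z\mapsto\cot\tfrac{\pi z}4\,|m|^z\tag{2.1}$$
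for $|\operatorname{Re}z|<2$, $z\neq0$.

If $\phi$ is locally bounded and $0<|a|<2$, then at infinity
$$\phi=\mathcal O(|m|^a)\quad\Longrightarrow\quad w=\text{const}+\mathcal O(|m|^a).\tag{2.2}$$
Indeed, a compactly supported part of $\phi$ contributes $\mathcal O(m^{-2})$, and the convolution formula applies to the rest.

Let $\hat f(z)=\int_0^\infty f\,m^{-z}\,dm/m$. Suppose $f=\mathcal O(m^b)$ at $0$ and $f=\mathcal O(m^a)$ at infinity, with $a<b$. Then $\hat f$ is holomorphic and rapidly decreasing in $a<\operatorname{Re}z<b$. If finitely many pure powers are added at either end, $\hat f$ is defined by meromorphic continuation and has at most simple poles at their exponents. We have $\widehat{Df}=z\hat f$ and $\widehat{mf}(z)=\hat f(z-1)$.

By (2.1), the map $\phi\mapsto(D\phi+w)|_{m>0}$ has the symbols
$$p_e(z)=z-\tan\tfrac{\pi z}4,\qquad p_o(z)=z+\cot\tfrac{\pi z}4$$
on even and odd functions respectively. Since $\operatorname{Re}\tan(a+ib)=\sin2a/(\cos2a+\cosh2b)$,
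$$\operatorname{Re}p_e\ge\tfrac12-\tan\tfrac\pi8>0\ \text{ on }\operatorname{Re}z=\tfrac12,\qquad \operatorname{Re}p_o\ge\operatorname{Re}z\ \text{ on }0<\operatorname{Re}z<2.\tag{2.3}$$
Both symbols are odd, and $p_o(i\tau)=i(\tau-\coth\frac{\pi\tau}4)$. Hence the only zeros of $p_o$ in $|\operatorname{Re}z|<2$ are the simple zeros $\pm i\mu$.

### Function spaces

For $0\le\delta\le1$ put $r=(y^2+\delta^2)^{1/2}$ and
$$L^2_\delta=L^2\Big(\frac{r^{1/2}}{1+r}\,dy\Big),\qquad\|\psi\|_{X_\delta}^2=\|\psi\|_{L^2_\delta}^2+\|r\psi'\|_{L^2_\delta}^2 .$$
For $\psi\in X_\delta$ we always write $\phi=\int_0^y\psi$ and $w=\mathcal W\psi$.

The weights are uniformly in the Muckenhoupt class $A_2$, and $H$ commutes with $\partial_y$ and $y\partial_y$. Therefore $\psi\mapsto H\psi$, $\phi/y$ and $w/y$ are uniformly bounded operators on $L^2_\delta$ and on $X_\delta$. Sobolev's inequality on intervals of length comparable to $r$ gives
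$$r|\psi|+r|H\psi|+|\phi|+|w|\le C(r^{1/4}+r^{3/4})\|\psi\|_{X_\delta}.\tag{2.4}$$

Define
$$Mf(y)=\frac1{y-1}\int_1^yf,\qquad M_1f(y)=\int_0^1t\,f(1+t(y-1))\,dt .$$
Then $(Mf)'=M_1f'$. By Minkowski's inequality, $M_1$ has norm at most $2/3$ on $H^j(\mathbb R)$ for every $j\ge0$.

**Lemma 3.** Suppose $f\in X_0$ satisfies $f=\Phi(y,Mf,MHf)$ near $y=1$, with $\Phi$ smooth. Let $a_1(y),a_2(y)$ be the derivatives of $\Phi$ in its last two arguments, evaluated along the solution. If $a_1(1)^2+a_2(1)^2<9/4$, then $f$ is smooth near $1$.

*Proof.* Away from $1$, $M$ gains a derivative and $H$ preserves local Sobolev regularity. So $f$ is smooth on a punctured neighborhood of $1$.

Suppose $f\in H^j$ near $1$, with $j\ge1$. Then $a_1,a_2\in H^j$ there. Let $u=(\zeta f)'$, where $\zeta$ is a cutoff to a small neighborhood of $1$, and let
$$\tilde a_i=a_i(1)+\chi\big((y-1)/\epsilon\big)\,(a_i-a_i(1)).$$
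Then
$$u-\tilde a_1M_1u-\tilde a_2M_1Hu\in H^j(\mathbb R).$$
Near $1$ this follows by differentiating the equation. Elsewhere it holds term by term.

Dilate about $1$ by the factor $1/\epsilon$, which commutes with $M_1$ and $H$. After dilation, $\tilde a_i-a_i(1)\to0$ in $H^j$ as $\epsilon\to0$. So $\tilde a_1M_1+\tilde a_2M_1H$ has norm at most $\frac23(a_1(1)^2+a_2(1)^2)^{1/2}+o(1)<1$ on both $L^2$ and $H^j$. The Neumann series gives $u\in H^j$, and induction finishes the proof. ∎

## 3. The traveling wave

Traveling waves were constructed in [HTW]. We need precise asymptotics and nondegeneracy, and we include a short existence proof. In this section the variable is $x$, and $m=\operatorname{sgn}(x)|x|^{1/2}$.

**Proposition 4.** There is a smooth even function $U$ such that, with $G=2/U$,
$$U'=HG,\quad U(0)=1,\quad U'>0\text{ on }(0,\infty),\quad U\asymp\langle x\rangle^{1/2},\quad|U^{(j)}|\le C_j\langle x\rangle^{1/2-j}.$$
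For some $A\in\mathbb C$, at infinity,
$$U=2|m|+\mathcal O(1),\qquad E:=2xG-\int_0^xG=g_A+\mathcal O(|m|^{-2/3}).\tag{3.1}$$
If $A=0$, then also $S:=U-2xU'=\mathcal O(|m|^{-2/3})$.

*Proof. Existence.* Let
$$Kf(x)=\frac1\pi\int_0^\infty\log\Big|\frac{x+y}{x-y}\Big|f(y)\,dy .$$
For even $G$ decreasing to zero, $HG=K(-G')$ on $x>0$.

Fix $N>1$. The nondecreasing functions $U:(0,1)\to[1,N]$ form a compact convex subset of $L^1$. For each such $U$, the operator $U^{-1}KU^{-1}$ on $L^2(0,1)$ is symmetric and Hilbert–Schmidt, has positive kernel, and depends continuously on $U$. Its norm $\lambda$ is therefore a simple eigenvalue, and the positive normalized eigenfunction $e$ depends continuously on $U$. By Schauder's theorem, the map
$$U\mapsto1+(N-1)\int_0^xUe\Big/\int_0^1Ue$$
has a fixed point. It satisfies $K(1_{(0,1)}U'/U^2)=\lambda U'$.

After a dilation we obtain $U_N$, increasing from $1$ to $N$ on an interval $[0,R_N]$. With $q_N=2/U_N^2$,
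$$U_N'=K(1_{(0,R_N)}q_NU_N'),\qquad\|q_N^{1/2}Kq_N^{1/2}\|_{L^2(0,R_N)\to L^2(0,R_N)}=1 .$$
The norm of $K$ on $L^2(0,x)$ is a constant multiple of $x$. Since $q_N$ decreases, $xq_N(x)\le C$. Thus $U_N\gtrsim\langle x\rangle^{1/2}$.

Let $G_N=2/U_N-2/N$, extended evenly and by zero. Then $U_N=1+\mathcal WG_N\le1+Cx^{1/2}$, so $R_N\to\infty$. Helly's theorem and dominated convergence give an even limit $U\asymp\langle x\rangle^{1/2}$, nondecreasing for $x>0$, with $U=1+\mathcal W(2/U)$.

Bootstrapping in $U'=H(2/U)$ gives smoothness. Applied to $R^{-1/2}U(Rx)$ on $|x|\asymp1$, it gives the derivative bounds. Put $q=2/U^2$. Then $U'=K(qU')$, so $U'>0$ for $x>0$.

*Leading asymptotics.* The Poisson extension of $U$ has inward normal derivative $-\Lambda U=2/U$. Write the extension as $e^{s/2}u(s,\vartheta)$ in polar coordinates $(e^s,\vartheta)$. Then
$$u_{ss}+u_s+\tfrac14u+u_{\vartheta\vartheta}=0,\qquad u_\vartheta(s,0)=2/u(s,0),$$
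and $u$ is symmetric about $\vartheta=\pi/2$. Hence
$$\frac d{ds}\Big[\int_0^\pi\big(\tfrac12u_s^2+\tfrac18u^2-\tfrac12u_\vartheta^2\big)d\vartheta-4\log u(s,0)\Big]=-\int_0^\pi u_s^2\,d\vartheta .$$
For $s\ge0$, $u$ and all its derivatives are bounded, and $u(s,0)$ is bounded below. So $u_s\in L^2$, and every limit of translates of $u$ is independent of $s$. Such a limit is a multiple of $\cos(\frac\vartheta2-\frac\pi4)$, and the boundary condition forces its boundary value to be $2$. Thus $v:=U-2|m|=o(|m|)$.

*The next term.* The function $v$ is conjugate to the odd function $\phi=\int_0^xG-2m$. For $m>0$, the identity $UG=2$ reads
$$D\phi+v=n,\qquad n:=v^2/U .$$
The functions $\phi$, $v-1$ and $n-1$ are $\mathcal O(m)$ on $(0,\infty)$. By (2.1) on the line $\operatorname{Re}z=1$, we have $v-1=Z*(n-1)$, a convolution in $s=\log m$ with symbol $\cot(\pi z/4)/p_o(z)$.

This symbol is holomorphic in $0<\operatorname{Re}z<2$ and is $O(1/|z|)$ at infinity. Hence $e^{-as}Z\in L^2$ for all $0<a<2$, and consequently $e^{-as}Z\in L^1$ for all such $a$.

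Since $v=o(m)$, for every $\epsilon>0$ we have $|n-1|\le\epsilon|v-1|+C_\epsilon m^{1/10}$. Estimate the convolution in the supremum norm with weight $(m^{1/10}+\epsilon'm^{3/2})^{-1}$, absorb the $\epsilon$ term, and let $\epsilon'\to0$. This gives $|v-1|\le Cm^{1/10}$. Interpolation with $v-1=\mathcal O(m)$ yields $v=\mathcal O(m^{1/8})$ and $n=\mathcal O(m^{-3/4})$ at infinity.

Now $\hat\phi=\hat n/p_o$. In $-\frac34<\operatorname{Re}z<1$, the only pole of $\hat n$ is a simple one at $0$, and the pole of $p_o$ cancels it. Moving the inversion contour to $\operatorname{Re}z=-\frac23$ gives $\phi=g_{A'}+\mathcal O(|m|^{-2/3})$. Finally,
$$E=(D-1)\phi,\qquad v=n-D\phi,\qquad S=(1-D)v\qquad(m>0).$$
The assertions follow with $A=(i\mu-1)A'$. ∎

We will show in Section 5 that $A\ne0$.

**Lemma 5.** Let $\psi,\langle x\rangle\psi'\in L^2(\langle x\rangle^{1/2}dx)$. Put $w=\mathcal W\psi$ and $\mathcal J\psi=\psi+qw$.

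1. $\int(\mathcal J\psi)\,U'=0$.
2. If $A=0$, then $\int(\mathcal J\psi)\,S=0$.
3. If $\mathcal J\psi=0$ and $w'(0)=0$, then $\psi=0$.

*Proof.* We have $w'\in L^2(\langle x\rangle^{1/2}dx)$ and $|w|\lesssim\langle x\rangle^{1/4}$. These bounds justify the integrations below.

(1) Since $qU'=-G'$, we get $\int qwU'=\int GH\psi=-\int\psi U'$.

(2) We have $qS=E'$. Also $-S$ is conjugate to $E$, and both are $O(|x|^{-1/3})$, so $HE=-S$. Thus $\int qwS=-\int EH\psi=-\int\psi S$.

(3) The operator $\mathcal J$ preserves parity. For even $\psi$ we use a version of the monotonicity argument of [FLS]. We have $Hw'=qw$, $w'$ is odd and $w(0)=0$. Hence
$$-\frac1\pi\int_0^\infty\!\!\int_0^\infty\frac{w'(x)w'(y)}{x+y}\,dx\,dy=\int_0^\infty w'Hw'=-\frac12\int_0^\infty q'w^2 .$$
The left side is nonpositive and $q'<0$. So $w=0$.

For odd $\psi$ we have $w=K(qw)$ on $x>0$, so $|w|\le K(q|w|)$. Integrating against $qU'$ gives equality, because $K(qU')=U'$. Hence $w$ has one sign on $(0,\infty)$. Then $0=w'(0)=\frac2\pi\int_0^\infty qw\,dy/y$ forces $w=0$. ∎

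## 4. The linearization at the singular profile

Linearize (1.2) at (1.3), let $d$ be the variation of $c$, and allow an oscillatory source. The result is
$$(m-1)\phi_m-\phi-\frac w{|m|}-d\,m+g_\ell=\text{const}\qquad(y\ne0).\tag{4.1}$$
The next proposition says that an oscillation and a change of exponent can only occur together.

**Proposition 6.** Let $\psi\in X_0$, $d\in\mathbb R$ and $\ell\in\mathbb C$ satisfy (4.1). If $d=0$ or $\ell=0$, then $d=\ell=0$ and $\phi\in\operatorname{span}\{m,|m|\}$.

*Proof. Step 1: regularity.* Subtract the value of (4.1) at $y=1$ and solve for $\psi$. Lemma 3 applies with $a_1(1)=a_2(1)=1$, so $\psi$ is smooth near $1$. Away from $1$, (4.1) expresses $\psi$ through $\phi/y$ and $w/y$, which have one more $D$-derivative. By induction $D^j\psi\in X_0$ for all $j$. Thus
$$\phi,\ w=\mathcal O(|m|^{1/2}+|m|^{3/2}).$$

*Step 2: reduction to a decaying solution.* For a conjugate pair $F=\phi+iw$, put
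$$LF=\frac{D\phi}m+\frac w{|m|}.$$
Then $DL=L(D-1)$ and $L(m+i|m|)=2$. The operator $L$ annihilates real constants and $|m|-im$.

Let $F_{\rm osc}$ be the pair given by (2.1) with real part $g_{\ell/(i\mu-1)}$. Since $p_o(i\mu)=0$, we have $LF_{\rm osc}=0$. Add $F_{\rm osc}$ and a suitable real constant to $\phi+iw$. We obtain a pair $F_0=\phi_0+iw_0$ with
$$(D-1)\phi_0=LF_0+d\,m .$$
Define conjugate pairs $F_j=\phi_j+iw_j$ by
$$F_1=(D-1)F_0-d(m+i|m|),\qquad F_2=DF_1-2d,\qquad F_3=(D+1)F_2 .$$
The commutation rule gives
$$\phi_1=LF_0,\qquad\phi_2=LF_1,\qquad\phi_3=LF_2,\qquad(D+2)\phi_3=LF_3.\tag{4.2}$$
At the origin,
$$F_3=-2d+(D+1)D(D-1)F_{\rm osc}+\mathcal O(|m|^{1/2}).\tag{4.3}$$

At infinity, (4.2) and (2.2) give first $F_1=\mathcal O(|m|^{1/2})$, and then $F_2=i\kappa+\mathcal O(|m|^{-1/2})$ for some real $\kappa$. We claim that $\kappa=0$.

The even part $e_0$ of $\phi_0$ satisfies $(D-1)e_0=\mathcal O(|m|^{1/2})$. Hence $e_0=C|m|+\mathcal O(|m|^{1/2})$, and its conjugate is $-Cm+\mathcal O(|m|^{1/2})$. Because $L(|m|-im)=0$, the odd part of $\phi_1=LF_0$ is $\mathcal O(|m|^{-1/2})$. By (2.2), the even part of $w_2=Dw_1$ tends to zero. This proves the claim.

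One more use of (4.2) and (2.2) gives
$$F_3=\mathcal O(|m|^{-3/2})\quad\text{at infinity}.\tag{4.4}$$

*Step 3: a difference equation.* Let $e,o$ be the even and odd parts of $\phi_3$. By (4.3) and (4.4), $\hat e$ and $\hat o$ are meromorphic and rapidly decreasing in $-\frac32<\operatorname{Re}z<\frac12$, with these properties:

- The only possible pole of $\hat e$ is at $0$. It is absent if $d=0$.
- The only possible poles of $\hat o$ are simple ones at $\pm i\mu$. They are absent if $\ell=0$.
- $\hat o(0)=0$. Indeed, the even part of $w_3$ has no constant term at either end, so its transform $\cot(\pi z/4)\hat o(z)$ is regular at $0$.

Multiply the last equation in (4.2) by $m$ and transform. For $|\operatorname{Re}z|<\frac12$,
$$(z+1)\hat o(z-1)=p_e(z)\hat e(z),\qquad(z+1)\hat e(z-1)=p_o(z)\hat o(z).\tag{4.5}$$
In particular, $\hat o(-1)=0$ if $d=0$.

These identities continue $\hat o$ across both edges of the strip, without new poles and with rapid decay. The function $f(z)=\hat o(z)/z$ satisfies, for $z=-\frac12+i\tau$,
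$$f(z+1)=Q(z)f(z-1),\qquad Q(z)=\frac{(z+2)(z-1)}{p_e(z)p_o(z+1)}=\frac{\frac94+\tau^2}{p_e(\frac12-i\tau)\,p_o(\frac12+i\tau)}.$$

*Step 4: counting zeros.* By (2.3), both factors in the last denominator lie in the open right half-plane. So $Q$ avoids $(-\infty,0]$. Also $Q=1+O(1/|\tau|)$. The principal logarithm of $Q$ is therefore holomorphic and $O(1/|z|)$ in a thin strip around $\operatorname{Re}z=-\frac12$.

For $-\frac32<\operatorname{Re}z<\frac12$, set
$$\gamma(z)=\frac1{4i}\int_{-\frac12-i\infty}^{-\frac12+i\infty}\Big[\tan\frac{\pi(z-t)}2+\tan\frac{\pi(t+\frac12)}2\Big]\log Q(t)\,dt .$$
The bracket decays exponentially once $|t|$ exceeds $|z|$. A small shift of the contour continues $\gamma$ across both edges, with $|\gamma(z)|\le C\log(2+|z|)$. The residue theorem gives $\gamma(z+1)-\gamma(z-1)=\log Q(z)$ on $\operatorname{Re}z=-\frac12$.

Thus $fe^{-\gamma}$ extends to a $2$-periodic meromorphic function that tends to zero as $|\operatorname{Im}z|\to\infty$. It is a rational function of $e^{i\pi z}$ vanishing at $0$ and $\infty$. If $\ell=0$, it has no poles. If $d=0$, it has at most two poles and a third zero, coming from $z=-1$. In either case it vanishes identically.

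So $o=0$, and $e=0$ by (4.5). Then (4.3) gives $d=\ell=0$. Since $(D+1)\phi_2=0$ and $\phi_2$ is bounded near $0$, we get $\phi_2=D(D-1)\phi=0$. As $\phi(0)=0$, $\phi$ is a multiple of $m$ on each half-line. ∎

## 5. Proof of Theorem 2

### 5.1. The ansatz

For small $\delta>0$ let
$$U_\delta(y)=\delta^{1/2}U(y/\delta),\qquad G_\delta=2/U_\delta,\qquad Y_\delta=yG_\delta-\int_0^yG_\delta,$$
$$c_\delta=U_\delta(1)=2+\delta^{1/2}d_\delta,\qquad V_\delta=c_\delta y-U_\delta .$$
By (3.1), $d_\delta$ is bounded. As $\delta\to0$, smoothly away from $y=0$,
$$G_\delta\to1/|m|,\qquad Y_\delta\to-m,\qquad V_\delta\to2|m|(m-1).$$
Together with $U_\delta\asymp r^{1/2}$, this gives $V_\delta/(y-1)\asymp(r/(1+r))^{1/2}$.

For $\psi\in X_\delta$ set
$$\Omega=G_\delta+\delta^{1/2}\psi,\qquad W=U_\delta+\delta^{1/2}w,\qquad c=W(1),\qquad\Theta=\int_1^y\Omega .$$
A direct expansion gives
$$(cy-W)\Omega-(c-1)\int_0^y\Omega=-2+\delta^{1/2}\big[N_0+N_1\psi+\delta^{1/2}N_2(\psi,\psi)\big],$$
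where
$$\begin{aligned}N_0&=E(y/\delta)+d_\delta Y_\delta,\\N_1\psi&=V_\delta\psi-G_\delta w-(c_\delta-1)\phi+w(1)Y_\delta,\\N_2(\psi_1,\psi_2)&=(w_1(1)y-w_1)\psi_2-w_1(1)\phi_2 .\end{aligned}$$
Let $\Pi N=(N-N(1))/V_\delta$. Then (1.2) holds exactly when $\Pi$ annihilates the bracket.

We have
$$\|\Pi N_0\|_{X_\delta}\le C,\qquad\|\Pi N_2(\psi_1,\psi_2)\|_{X_\delta}\le C\delta^{-1/4}\|\psi_1\|_{X_\delta}\|\psi_2\|_{X_\delta}.\tag{5.1}$$
The first bound holds because $\Pi N_0$ and $r(\Pi N_0)'$ are $O(r^{-1/2})$. For the second, let $\|\psi_1\|=1$ and $a=(w_1(1)y-w_1)/V_\delta$. This multiplier is bounded in $H^1(\frac12,2)$. Elsewhere (2.4) gives $|a|+r|a'|\le C(1+r^{-1/4})$.

Write $\Pi N_1=I-\mathcal K_\delta$, so that
$$\mathcal K_\delta\psi=\Pi\big[G_\delta w+(c_\delta-1)\phi-w(1)Y_\delta\big].$$
By the bounds in Section 2, $\mathcal K_\delta$ is uniformly bounded on $X_\delta$.

We add three real unknowns and three conditions. Let $g_\ell^\delta=(1-\chi(y/\delta))g_\ell$ and $h=\chi U'$. Define the uniformly bounded operator $\mathcal T_\delta:X_\delta\times\mathbb C\times\mathbb R\to X_\delta\times\mathbb R^3$ by
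$$\mathcal T_\delta(\psi,\ell,k)=\Big(\Pi\big[N_1\psi+g_\ell^\delta+k\delta^{-1/4}h(y/\delta)\big],\ w(1),\ \phi(1),\ \delta^{3/4}w'(0)\Big).$$

A bounded sequence $(\psi_n,\ell_n,k_n)$ with $\delta_n\to0$ has two kinds of subsequential limit.

*Outer limit.* We have $\psi_n\to\psi\in X_0$ locally uniformly away from $0$. By (2.4) and dominated convergence, $\phi_n\to\phi$ and $w_n\to w$ locally uniformly.

*Inner limit.* The functions $\Psi_n(x)=\delta_n^{3/4}\psi_n(\delta_nx)$ converge locally uniformly to some $\Psi$ in the space of Lemma 5. Again by (2.4), and since $H\Psi_n$ is bounded in $H^1_{\rm loc}$, we have $\mathcal W\Psi_n\to\mathcal W\Psi$ in $C^1_{\rm loc}$. Under the same rescaling, the first component of $\mathcal T_{\delta_n}(\psi_n,\ell_n,k_n)$ converges to
$$\mathcal J\Psi-kh/U,\qquad k=\lim k_n.\tag{5.2}$$
All other terms are $O(\delta_n^{1/4})$ on bounded sets of $x$.

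### 5.2. Uniform invertibility

**Proposition 7.** For small $\delta$, $\mathcal T_\delta$ is invertible and $\|\mathcal T_\delta^{-1}\|\le C$.

*Proof. Step 1: a compactness statement.* Let $\delta_n\to0$, or let $\delta_n$ be a fixed small number. Let $t\in[0,1]$. Suppose that $\psi_n$ is bounded in $X_{\delta_n}$, that $\psi_n\to0$ locally uniformly away from $0$, and that $\|(I-t\mathcal K_{\delta_n})\psi_n\|_{X_{\delta_n}}\to0$. We claim:

(a) $\|\psi_n1_{|y|\ge\epsilon}\|_{L^2_{\delta_n}}\to0$ for every $\epsilon>0$.

(b) If $\|\psi_n\|_{L^2_{\delta_n}}\to0$, then $\|\psi_n\|_{X_{\delta_n}}\to0$.

Note that $\phi_n,w_n\to0$ locally uniformly. For large $R$ and $|y|\ge R$,
$$|\mathcal K_{\delta_n}\psi_n|\le\tfrac35|\phi_n/y|+CR^{-1/2}|w_n/y|+o(1)|y|^{-1/2}.$$
Hardy's inequality in $L^2(|y|^{-1/2}dy)$ has constant $4/3$. Hence the number
$$a=\limsup_n\|\psi_n1_{|y|>R}\|_{L^2(|y|^{-1/2}dy)}$$
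satisfies $a\le\frac45a+CR^{-1/2}$. By local convergence, $a$ does not depend on $R$. So $a=0$, which proves (a).

For (b), let $B$ be a small interval centered at $1$. Outside $B$, differentiation gives
$$\|r(\mathcal K_\delta\psi)'1_{B^c}\|_{L^2_\delta}\le C_B\|\psi\|_{L^2_\delta}.$$
So $r\psi_n'\to0$ there in the weighted norm. On $B$,
$$\mathcal K_\delta\psi=a_1M\psi+a_2MH\psi+w(1)\Pi[G_\delta-Y_\delta],$$
where the smooth coefficients $a_1,a_2$ are as close to $1$ as we wish if $B$ and $\delta$ are small.

Let $u_n=(\zeta\psi_n)'$, with $\zeta\in C_c^\infty(\frac12,2)$ equal to $1$ near $\overline B$. Then $\|u_n\|_2=\|\psi_n'\|_{L^2(B)}+o(1)$. Since $\|M_1(1+H)\|_{L^2\to L^2}\le\frac23\sqrt2<0.95$,
$$\|\psi_n'\|_{L^2(B)}\le\|a_1M_1u_n+a_2M_1Hu_n\|_{L^2(B)}+o(1)\le0.99\,\|\psi_n'\|_{L^2(B)}+o(1).$$
This proves (b).

*Step 2: the index.* Fix $\delta$. Weakly null sequences in $X_\delta$ converge to zero locally uniformly on $\mathbb R$. By Step 1, no weakly null sequence of unit vectors has $(I-t\mathcal K_\delta)\psi_n\to0$. So $I-t\mathcal K_\delta$ is semi-Fredholm for $0\le t\le1$, and its index is zero by continuity. Hence $\mathcal T_\delta$ is Fredholm of index zero. It remains to bound it below uniformly.

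*Step 3: both limits vanish.* Suppose $\delta_n\to0$, $\|(\psi_n,\ell_n,k_n)\|=1$ and $\mathcal T_{\delta_n}(\psi_n,\ell_n,k_n)\to0$.

The outer limit solves (4.1) with $d=0$. By Proposition 6, $\ell=0$, $\phi=am+b|m|$ and $w=a|m|-bm$. The conditions $\phi(1)=w(1)=0$ give $\psi=0$.

The inner limit satisfies $\mathcal J\Psi=kh/U$ and $(\mathcal W\Psi)'(0)=0$. Since $\int hU'/U>0$, Lemma 5 gives $k=0$ and then $\Psi=0$.

Step 1 now applies with $t=1$. We conclude that $\psi_n\to0$ in $L^2_{\delta_n}$ on $\{|y|\ge\epsilon\}$ and on $\{|y|\le R\delta_n\}$, for every $\epsilon$ and $R$. On the second set, also $w_n/y\to0$ in this norm.

*Step 4: intermediate scales.* Let $\tilde\psi_n=\psi_n1_{\delta_n<|y|<1}$ and $\tilde w_n=\mathcal W\tilde\psi_n$. Then $\psi_n-\tilde\psi_n$ and $(w_n-\tilde w_n)/y$ tend to zero in $L^2_{\delta_n}$.

Let $\|\cdot\|_*$ be the norm of $L^2(|y|^{1/2}dy)$. By (2.3), $|p_e(z)/z|$ and $|p_o(z)/z|$ are bounded below on $\operatorname{Re}z=\frac12$. Plancherel's theorem for the Mellin transform gives
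$$\|\tilde\psi_n\|_*\le C\Big\|\tilde\psi_n+\frac{\tilde w_n}{2|y|}\Big\|_* .$$
The contribution of $|y|\le R\delta_n$ to the right side tends to zero by Step 3. So does that of $|y|\ge\epsilon$, because $\tilde w_n\to0$ pointwise and $|\tilde w_n|\le C\log(2+|y|)$. In between, (3.1) gives
$$\Big|\mathcal K_{\delta_n}\psi_n+\frac{w_n}{2|y|}\Big|\le C(R^{-1/2}+\epsilon^{1/2})\frac{|w_n|+|\phi_n|}{|y|}+o(1)|y|^{-1/2}.$$
Therefore $\limsup\|\tilde\psi_n\|_*\le C(R^{-1/2}+\epsilon^{1/2})$, and this upper limit must be zero. By (b), $\|\psi_n\|_{X_{\delta_n}}\to0$, a contradiction. ∎

**Corollary 8.** $A\ne0$.

*Proof.* Solve $\mathcal T_\delta(\psi,\ell,k)=(\delta^{-3/4}(\chi S)(y/\delta),0,0,0)$. The solutions are bounded, and by (5.2) an inner limit satisfies $\mathcal J\Psi=\chi S+kh/U$. The function $h/U$ is odd and $S$ is even. If $A=0$, Lemma 5(2) gives $\int\chi S^2=0$. This contradicts $S(0)=1$. ∎

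### 5.3. The nonlinear problem

For $(d,b)$ in a bounded subset of $\mathbb R^2$, consider
$$\mathcal T_\delta(\psi,\ell,k)=\big(-\Pi N_0-\delta^{1/2}\Pi N_2(\psi,\psi),\ d-d_\delta,\ b,\ 0\big).$$
By (5.1) and Proposition 7, this is a contraction on a ball of fixed radius, with Lipschitz constant $O(\delta^{1/4})$. For small $\delta$ it has a uniformly bounded solution. The solution is continuous in $(\delta,d,b)$, since for $\delta>0$ the spaces $X_\delta$ coincide and the operators depend continuously on $\delta$.

The solution has $c=2+\delta^{1/2}d$ and satisfies
$$W\Omega=J_0+J+k\delta^{1/4}h(y/\delta),\qquad J:=cy\Omega-(c-1)\int_0^y\Omega+\delta^{1/2}g_\ell^\delta,\tag{5.3}$$
with a constant $J_0=2+O(\delta^{1/2})$. It is a profile if $\ell=k=0$.

**The value of $\ell$.** Let $A_\delta=A\delta^{-i\mu/2}$. By (3.1), $E(y/\delta)-g_{A_\delta}\to0$ away from $0$. Thus, along any sequence on which the parameters converge, an outer limit solves (4.1) with the pair $(d,\ \ell+\lim A_\delta)$.

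Taking $d=1$ produces a solution $\psi^\Gamma$ of (4.1) with some pair $(1,\Gamma)$. Proposition 6 shows that $\Gamma\ne0$. For a general outer limit, subtract $d\psi^\Gamma$ and apply Proposition 6 again. This gives
$$\ell=d\,\Gamma-A_\delta+o(1)\qquad(\delta\to0),\tag{5.4}$$
uniformly for bounded $(d,b)$.

It also gives $\phi-d\phi^\Gamma\in\operatorname{span}\{m,|m|\}$. Put $d_0=|A/\Gamma|>0$ and restrict to $|d|\le2d_0$. Using the prescribed values of $w(1)$ and $\phi(1)$, every outer limit satisfies
$$\|\psi-b\psi^+\|_{X_0}\le C,\qquad\psi^+=\tfrac12y^{-1/2}1_{y>0},\tag{5.5}$$
with $C$ independent of $b$. Here $\phi^+=\max(m,0)$ and $w^+=\max(-m,0)$.

**The sign of $k$.** On the support of $\chi$, (2.4) gives $W>0$ and
$$W'/W=U_\delta'/U_\delta+O(\delta^{1/2}r^{-5/4}).\tag{5.6}$$
Multiply (5.3) by $\chi W'/W$ and integrate:
$$k\delta^{1/4}\int h(y/\delta)\frac{W'}W=\int\chi\,\Omega H\Omega+J_0\int\chi'\log W-\int\chi J\frac{W'}W.\tag{5.7}$$
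The integral on the left tends to $\int hU'/U>0$. We divide by $\delta^{1/2}$ and examine the right side along a sequence with outer limit $\psi$.

The first term is $\mathcal B(\Omega,\Omega)$, where
$$\mathcal B(f,g)=\frac1{2\pi}\iint\frac{\chi(x)-\chi(y)}{x-y}f(x)g(y)\,dx\,dy .$$
The kernel is $O(\langle x\rangle^{-1}\langle y\rangle^{-1})$. By parity, $\mathcal B(G_\delta,G_\delta)=0$ and $\int\chi'\log U_\delta=0$. So the first two terms, divided by $\delta^{1/2}$, tend to $2\mathcal B(|m|^{-1},\psi)+\int\chi'w/|m|$.

For the third term, write
$$\delta^{-1/2}J=\big[E(y/\delta)+g_\ell^\delta\big]+dY_\delta+\big[cy\psi-(c-1)\phi\big].$$
This is bounded on the support of $\chi$, so the error in (5.6) contributes $O(\delta^{1/4})$. For $|y|>\delta$,
$$\big[E(y/\delta)+g_\ell^\delta\big]\frac{U_\delta'}{U_\delta}=\frac{g_{A_\delta+\ell}}{2y}+O\big((1+|\ell|)\,\delta^{1/3}|y|^{-4/3}\big).$$
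Since $g_{A_\delta+\ell}$ oscillates in $\log|y|$, the first bracket contributes at most $C(1+|\ell|)$, including the region $|y|\le\delta$. The term $dY_\delta$ contributes at most $C|d|$. The contribution of the last bracket converges by (2.4) and dominated convergence.

Using (5.4), we obtain
$$\delta^{-1/4}k\Big(\int\frac{hU'}U+o(1)\Big)=\mathcal E(\psi)+O(1)+o(1),$$
where the $O(1)$ bound is independent of $b$, and
$$\mathcal E(\psi)=2\mathcal B(|m|^{-1},\psi)+\int\frac{\chi'w}{|m|}-\int\chi\,\frac{2y\psi-\phi}{2y}$$
is a bounded linear functional on $X_0$.

For $\psi^+$, the third integral is $0$ and the second is $1$. In the first, the region $x<0$ contributes zero by antisymmetry. To evaluate the rest, write $\chi$ as an average of indicators of symmetric intervals and use scale invariance:
$$2\mathcal B(|m|^{-1},\psi^+)=-\frac1\pi\int_0^1\!\!\int_1^\infty\frac{dy\,dx}{(y-x)\sqrt{xy}}=-\frac1\pi\sum_{j\ge0}\frac1{(j+\frac12)^2}=-\frac\pi2 .$$
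Thus $\mathcal E(\psi^+)=1-\pi/2<0$. By (5.5), we can fix $b_0$ so large that, for all small $\delta$ and all $|d|\le2d_0$,
$$k<0\ \text{ when }b=b_0,\qquad k>0\ \text{ when }b=-b_0.\tag{5.8}$$

### 5.4. Matching

Write $A_\delta/\Gamma=d_0e^{i\varphi}$, where $\varphi=\varphi_0+\frac\mu2\log(1/\delta)$. Then (5.4) reads
$$\ell/\Gamma=d-d_0e^{i\varphi}+o(1).$$
For large $n$, consider the box
$$|d|\le2d_0,\qquad|\varphi-n\pi|\le\pi/2,\qquad|b|\le b_0 .$$
By this formula and (5.8), the functions $\operatorname{Re}(\ell/\Gamma)$, $\operatorname{Im}(\ell/\Gamma)$ and $k$ have opposite signs on the corresponding pairs of opposite faces. The Poincaré–Miranda theorem gives a point with $\ell=k=0$.

At this point $\varphi=n\pi+o(1)$ and $d=(-1)^nd_0+o(1)$. Since $c=2+\delta^{1/2}d$, we obtain the stated formula for $c_n$, with $C_0=d_0e^{\varphi_0/\mu}$.

The multiplier bound following (5.1) gives $V:=cy-W=V_\delta(1+O(\delta^{1/4}))$. So $V/(y-1)\asymp1$ for each fixed $n$.

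The equation $\Omega=(c-1)\Theta/V$ gives smoothness away from $1$. Near $1$ it reads
$$\Omega=\frac{(c-1)M\Omega}{c-MH\Omega}.$$
Lemma 3 applies, because $a_1(1),a_2(1)\to1$ as $\delta\to0$.

Finally, $\Omega(1)>0$ and $V\Theta'=(c-1)\Theta$ imply that $\Theta$ has the sign of $y-1$. So $\Omega>0$. Since $V=cy+O(|y|^{3/4})$ at infinity, integration gives $|\Theta|\asymp|y|^{1-1/c}$ there. Thus $\Omega\asymp\langle y\rangle^{-1/c}$. This proves Theorem 2. ∎

## 6. Proof of Theorem 1

Fix a profile with $n$ large and odd, so that $1<c<2$. Translate the zero of $V$ to the origin. Then
$$\Omega+cy\Omega'=(\Omega\,\mathcal W\Omega)',\qquad V=cy-\mathcal W\Omega,\qquad V/y\asymp1 .$$
Because $c<2$, we have $\Omega\in L^2\cap L^\infty$. Induction in the identity $y\Omega'=(y/V)(H\Omega-1)\Omega$ gives $\Omega,y\Omega'\in H^j$ for every $j$.

We use the standard local theory for (1.1), which follows from energy estimates for all $\nu\ge0$ (see [D]). Data in $H^\infty$ have a unique smooth solution. It depends continuously on the data and continues as long as $\|\theta_x\|_{H^1}$ stays bounded.

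### 6.1. Rescaling

Let $T=e^{-s_0}$ with $s_0$ large, and $s=-\log(T-t)$. Let $\dot x(t)=-H\theta(x(t),t)$ with $x(0)=0$, and put
$$f(y,s)=e^{-s}\theta_x(x(t)+e^{-cs}y,t).$$
Then
$$\partial_sf+f+cyf'=(f\,\mathcal Wf)'-\varepsilon\Lambda^\sigma f,\qquad\varepsilon=\nu e^{-(1-c\sigma)s}.$$

Put $\lambda=2\pi e^{cs}$. On the line let $I_s=\mathbb R$. On the circle, $f$ has period $\lambda$; we let $I_s=[-\lambda/2,\lambda/2]$ and use the periodic $H$ in $\mathcal Wf=\int_0^yHf$.

Let $\chi_s=\chi(y/\lambda)$ and $\Omega_s=\chi_s\Omega$, extended periodically in the second case. For every $j$,
$$\|\Omega_s-\Omega\|_{H^j(I_s)}+\|H\Omega_s-H_{\mathbb R}\Omega\|_{H^j(I_s)}\le C_j\lambda^{1/2-1/c}.\tag{6.1}$$
This follows from the tail bounds on $\Omega$. In the periodic case we also use $\|\Omega_s\|_{L^1(I_s)}\lesssim\lambda^{1-1/c}$ and the fact that the two Hilbert kernels differ by $O(1/\lambda)$, with all derivatives, at distances up to $3\lambda/4$.

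Since $(\partial_s+cy\partial_y)\chi_s=0$, the difference $\eta=f-\Omega_s$ solves
$$\partial_s\eta=\mathcal A_s\eta+(\eta\,\mathcal W\eta)'-\varepsilon\Lambda^\sigma\eta+\mathcal R,\tag{6.2}$$
where
$$\mathcal A_s\eta=-V_s\eta'+(H\Omega_s-1)\eta+\Omega_sH\eta+\Omega_s'\mathcal W\eta,\qquad V_s=cy-\mathcal W\Omega_s,$$
$$\mathcal R=(\Omega_s\mathcal W\Omega_s)'-\chi_s(\Omega\,\mathcal W_{\mathbb R}\Omega)'-\varepsilon\Lambda^\sigma\Omega_s .$$
By (6.1) and Hardy's inequality,
$$\|\mathcal R\|_{H^j(I_s)}\le C_je^{-\beta_0s},\qquad\beta_0=\min(1-c/2,\ 1-c\sigma)>0 .$$
Let $\mathcal A$ denote the operator $\mathcal A_s$ on $\mathbb R$ with $\Omega$ in place of $\Omega_s$.

### 6.2. An energy inequality

**Lemma 9.** There are $j\ge2$, a Hilbert norm $\|\cdot\|$ uniformly equivalent to that of $H^j(I_s)$, and $\beta_1,R,C>0$ such that
$$\frac d{ds}\|\eta\|^2\le-2\beta_1\|\eta\|^2+C\|\eta\|_{L^2(-R,R)}^2+Ce^{-2\beta_0s}\tag{6.3}$$
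whenever $s$ is large and $\|\eta\|$ is small. Solutions of $\partial_s\eta=\mathcal A\eta$ satisfy the same inequality without the last term.

*Proof.* On the circle, the motion of the endpoints of $I_s$ cancels the boundary terms from $cy\partial_y$. So the computation is the same in both settings.

The contribution of $\mathcal A_s$ to $\frac12\frac d{ds}\|\eta\|_2^2$ is
$$-(1-\tfrac c2)\|\eta\|_2^2+\int\Big(\tfrac12(H\Omega_s)\eta^2+\Omega_s\eta H\eta+y\Omega_s'\,\eta\,\frac{\mathcal W\eta}y\Big).$$
The coefficients $H\Omega_s$, $\Omega_s$ and $y\Omega_s'$ are bounded, and are small when $|y|$ and $s$ are large. By Hardy's inequality, the expression is at most
$$-\tfrac12(1-\tfrac c2)\|\eta\|_2^2+C\|\eta\|_{L^2(-R,R)}^2 .$$

Next let $\rho=c+\chi(y/R_1)(V/y-c)$ with $R_1$ large. Then $\rho\asymp1$, and $V'-V\rho'/\rho$ has a positive lower bound. Indeed, it equals $V/y$ where the cutoff is $1$, and is close to $c$ elsewhere. By (6.1), the same holds for $V_s$ when $s$ is large.

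For $u=\partial_y^j\eta$, the contribution of $\mathcal A_s$ to $\frac12\frac d{ds}\int\rho^{2j}u^2$ is
$$\int\rho^{2j}\Big[-j\Big(V_s'-V_s\frac{\rho'}\rho\Big)+\tfrac12V_s'+H\Omega_s-1\Big]u^2+\int\rho^{2j}\Omega_s\,uHu+O_j(\|\eta\|_{H^{j-1}}\|\eta\|_{H^j}).$$
Choose $j$ so that the bracket is at most $-2$.

The second integral equals $\frac12\int u\,[a,H]u$ with $a=\rho^{2j}\Omega_s$. It can be included in the error term, because
$$\|[a,H]\partial_yv\|_2\le C\|a\|_{H^2}\|v\|_2 .$$
This bound holds since the commutator symbol vanishes unless the frequency of $a$ is at least that of $v$ in modulus.

By interpolation, the whole contribution is at most $-\int\rho^{2j}u^2+C\|\eta\|_2^2$. Take $\|\eta\|^2=\|\eta\|_2^2+\epsilon_0\int\rho^{2j}u^2$ with $\epsilon_0$ small. This proves the estimate for the linear part.

The quadratic term contributes $O(\|\eta\|^3)$ after one integration by parts, since $\rho'$ has compact support. The dissipation contributes at most $C\varepsilon\|\eta\|^2$, by the pointwise inequality $u\Lambda^\sigma u\ge\frac12\Lambda^\sigma(u^2)$. Young's inequality handles $\mathcal R$. ∎

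### 6.3. The linear flow

The operator $\mathcal A$ is a bounded perturbation of $-V\partial_y$ on $H^j(\mathbb R)$. It therefore generates a strongly continuous group, with $C_c^\infty$ as a core.

If $\eta_n\rightharpoonup0$ and $\|\eta_n\|=1$, then $e^{t\mathcal A}\eta_n\to0$ in $L^2(-R,R)$ for every $t$. Lemma 9 gives $\limsup\|e^{\mathcal A}\eta_n\|\le e^{-\beta_1}$. So the essential spectral radius of $e^{\mathcal A}$ is at most $e^{-\beta_1}$.

Choose $0<\beta<\min(\beta_0,\beta_1)$ so that $e^{\mathcal A}$ has no spectrum of modulus $e^{-\beta}$. Let $\mathcal U(t)=e^{t(\mathcal A+\beta)}$. Let $P$ be the real, finite-rank spectral projection of $\mathcal U(1)$ for the spectrum outside the unit disk. Then $\mathcal U(t)(1-P)$ decays exponentially. Fix $\tau>0$ such that
$$\|\mathcal U(\tau)p\|\ge3\|p\|\qquad\text{for all }p\in\operatorname{ran}P .$$

Test functions with integral zero are dense in $H^j(\mathbb R)$. Hence there is a linear map $\iota$ from $\operatorname{ran}P$ into such functions with $P\iota=I$. For $\xi\in\operatorname{ran}P$ with $\|\xi\|\le2$, take
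$$f(\cdot,s_0)=\Omega_{s_0}-\frac{\int\Omega_{s_0}}{\int\chi_{s_0}}\chi_{s_0}+e^{-\beta s_0}\iota\xi,$$
with integrals over $I_{s_0}$. For large $s_0$, this function has integral zero and compact support in the interior of $I_{s_0}$. It defines $\theta_0\in C_c^\infty(\mathbb R)$ or $\theta_0\in C^\infty(\mathbb T)$.

Put
$$v=e^{\beta s}\eta,\qquad s_i=s_0+i\tau,\qquad p_i(\xi)=P\big(\chi_{s_i}v(s_i)\big).$$
The correction of the mean has norm $O(e^{-(1-c/2)s_0})$. So $v(s_0)=\iota\xi+o(1)$ and $p_0(\xi)=\xi+o(1)$ as $s_0\to\infty$.

### 6.4. Choosing the data

**Lemma 10.** There is $C_*$ such that the following holds for all large $s_0$ and all $i\ge0$. Suppose the solution exists up to $s_i$ and $\|p_0\|,\dots,\|p_i\|\le1$. Then it exists up to $s_{i+1}$, with
$$\sup_{[s_0,s_{i+1}]}\|v\|<C_*,\qquad\|p_{i+1}-\mathcal U(\tau)p_i\|<1 .$$

*Proof.* Consider solutions with $s_0\to\infty$, on time intervals where $\|v\|$ is uniformly bounded. By (6.2), $\partial_sv$ is bounded in $L^2_{\rm loc}$. After translating time, a subsequence of $\chi_sv$ converges weakly in $H^j(\mathbb R)$, locally uniformly in time, to some $v_\infty$.

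The quadratic, dissipative and residual terms vanish in the limit, since $0<\beta<\beta_0$. On bounded sets, $Hv-H_{\mathbb R}(\chi_sv)=O(\lambda^{-1/2})$. Thus $\partial_tv_\infty=(\mathcal A+\beta)v_\infty$. Integration along characteristics shows that $v_\infty$ evolves by $\mathcal U$.

Take $C_*>2\|\iota\|+1$. Suppose that, along a sequence with $s_0\to\infty$, $\|v\|$ first reaches $C_*$ at a time $s^*\le s_{i+1}$. At that time (6.3) gives
$$2(\beta_1-\beta)C_*^2\le C\|v(s^*)\|^2_{L^2(-R,R)}+o(1).$$
Translate $s^*$ to time $0$ and pass to the limit.

At some time in $[-\tau,0]$ we have $\|Pv_\infty\|\le1$. So $\|Pv_\infty(0)\|\le C$. If the limiting interval is $(-\infty,0]$, boundedness and exponential decay give $(1-P)v_\infty(0)=0$. Otherwise $v_\infty$ starts from some $\iota\xi$, and $\|(1-P)v_\infty(0)\|\le C$.

These constants do not depend on $C_*$. This is a contradiction if $C_*$ is large. The bound on $v$ follows, and it gives existence up to $s_{i+1}$. The last assertion follows from the same compactness argument on $[s_i,s_{i+1}]$. ∎

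If $P=0$, Lemma 10 already gives a bound for all $s\ge s_0$. Otherwise define
$$\mathcal D_0=\{\|\xi\|<2:\ \|p_0\|<1\},\qquad\mathcal D_{i+1}=\{\xi\in\mathcal D_i:\ \|p_{i+1}\|<1\}.$$
We claim that $\|p_i\|=1$ on $\partial\mathcal D_i$ and that the Brouwer degree $\deg(p_i,\mathcal D_i,0)$ is nonzero. For $i=0$ this follows from $p_0=\xi+o(1)$.

Assume the claim for $i$. By Lemma 10, $p_{i+1}$ is defined and continuous on $\overline{\mathcal D_i}$. On $\partial\mathcal D_i$ it has norm greater than $2$, and its straight-line homotopy to $\mathcal U(\tau)p_i$ avoids $0$. Homotopy invariance and excision prove the claim for $i+1$.

The nonempty nested compact sets $\overline{\mathcal D_i}$ have a common point $\xi$. Its solution exists for all $s\ge s_0$, and
$$\|f(s)-\Omega_s\|_{H^j(I_s)}\le Ce^{-\beta s}.$$
This gives the convergence in Theorem 1. Integrating over $0\le y\le1$,
$$\theta\big(x(t)+(T-t)^c,t\big)-\theta(x(t),t)=(T-t)^{c-1}\Big(\int_0^1\Omega+o(1)\Big).$$
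Hence $[\theta(t)]_{C^\alpha}\gtrsim(T-t)^{c-1-c\alpha}$, which diverges for $\alpha>1-1/c$. This proves Theorem 1. ∎
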